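# Automorphy of the Gromov–Witten theory of the Enriques Calabi–Yau threefold in all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every genus the full Gromov–Witten potential of the compact Enriques Calabi–Yau threefold converges, continues meromorphically to its eleven-dimensional Kähler moduli space, is quasimodular for $SL_2(\mathbb Z)\times O^+(2,10)$, and satisfies the BCOV holomorphic anomaly equations. The main step is a proof of the conjecture of Oberdieck and Williams that the descendent potentials of the Enriques surface are logarithmic orthogonal quasimodular forms.

## 1. Introduction

### 1.1 Previous results

Let $Y=X/\iota$ be an Enriques surface with K3 cover $X$. Let $E$ be an elliptic curve, and let $Q=(X\times E)/(\iota,-1)$ be the Enriques Calabi–Yau threefold.

Mirror symmetry [BCOV] predicts that the Gromov–Witten potentials of a Calabi–Yau threefold are expansions of global automorphic objects, with poles on the discriminant and with holomorphic anomaly equations. For $Q$ this prediction was developed in [KM, GKMW]. The following was known.

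- Maulik and Pandharipande [MP2] expressed the genus $\le2$ theory of $Q$ through the genus one theory of $Y$.
- Oberdieck [Ob] proved the Klemm–Mariño formula, which gives the invariants of $Q$ of degree zero on $E$. He also proved that each Fourier–Jacobi coefficient of a descendent potential of $Y$ is a quasi-Jacobi form.
- Oberdieck and Williams [OW] showed that the Klemm–Mariño series are orthogonal quasimodular forms. They conjectured that all descendent potentials of $Y$ are logarithmic orthogonal quasimodular forms.
- Guo, Wu and You [GWY] proved the Virasoro constraints for $Y$.

The BCOV structure is known in all genera for the quintic, which has one Kähler parameter [CGL, GJR]. For the Schoen threefold, modularity is known one Fourier–Jacobi coefficient at a time [OP2].

### 1.2 Notation

Let $L=H^2(Y,\mathbb Z)/\mathrm{torsion}\cong U\oplus E_8(-1)$, with closed positive cone $\mathcal C$ and tube domain $\mathcal T=L_{\mathbb R}+i\,\mathrm{int}\,\mathcal C$. Write $e(x)=e^{2\pi ix}$ and $q^\beta=e(\beta\cdot t)$. We identify vectors and covectors using the form on $L$.

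Give $M=\mathbb Z\oplus L\oplus\mathbb Z$ the form $(r,\beta,n)^2=2\beta^2-2rn$. Then $M\cong U\oplus U(2)\oplus E_8(-2)$. The group $\Gamma=O^+(M)$ acts on $\mathcal T$ by
$$\gamma Z(t)=j(\gamma,t)\,Z(\gamma t),\qquad Z(t)=(1,t,t^2).$$
Let $\mathcal H\subset\mathcal T$ be the locus orthogonal to a vector of norm $-2$. It is the divisor of Borcherds' weight $4$ form $\Phi$ [Bo].

For a tautological class $\alpha$ on $\overline M_{g,n}$ and homogeneous $a_i\in H^*(Y)$, define the *potential*
$$\Omega_{g,n}(\alpha;a_1,\dots,a_n)=\sum_\beta q^\beta\int_{[\overline M_{g,n}(Y,\beta)]^{\rm vir}}\alpha\prod_i \mathrm{ev}_i^*a_i .$$
Its *weight* is $k=2g-2+\sum\deg_{\mathbb C}a_i$. This is also the degree of the Gromov–Witten class on $\overline M_{g,n}$. The genus zero theory of $Y$ is classical, so the descendent potentials are among these series. Conversely, they determine all the others by the splitting and unit axioms.

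We use Givental's action without translation [PPZ, §2]. Let $\Omega$ be a cohomological field theory (CohFT) on $H$. Let $P(z):H'\to H[[z]]$ be *symplectic*, meaning invertible with $(P(-z)a,P(z)a')=(a,a')$. Then $P^\#\Omega$ is the sum over stable graphs with $\Omega$ at the vertices, $P(-\psi)$ on the legs, and
$$\frac{\Delta_H-(P(-\psi)\otimes P(-\psi'))\Delta_{H'}}{\psi+\psi'}\tag{1}$$
on the edges. Here $\Delta$ denotes the diagonal. We have $(P_1P_2)^\#=P_2^\#P_1^\#$.

For $v\in L_{\mathbb C}$ put $U_v(1)=0$, $U_v(D)=(v\cdot D)1$ and $U_v(\mathrm{pt})=v$. These operators are self-adjoint and commute. Define
$$\Omega[v]=(e^{2zU_v})^\#\Omega,\qquad\text{so that}\quad \Omega[v][v']=\Omega[v+v'].$$
Each potential of $\Omega[v]$ is a polynomial in $v$ and the potentials of $\Omega$. It is homogeneous of weight $k$ when $v$ has weight $1$. Its linear term, with gluing pushforwards understood, is
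$$\mathcal L_v\Omega_g(a)=2\Omega_{g-1}(a,v,1)+2\sum_{\substack{g_1+g_2=g\\ I\sqcup J}}\Omega_{g_1}(a_I,v)\,\Omega_{g_2}(a_J,1)-2\sum_i\psi_i\,\Omega_g(\dots,U_va_i,\dots).\tag{2}$$

Finally, let $\rho_\gamma$ act on $H^0,H^2,H^4$ by $1$, $d\gamma$ and $j^{-2}$ respectively, and set
$$(\gamma^*\Omega)_{g,n}(\alpha;a_i)(t)=j^{2-2g}\,\Omega_{g,n}(\alpha;\rho_\gamma a_i)(\gamma t).$$
Then $\gamma^*(\Omega[v])=(\gamma^*\Omega)[\gamma^*v]$, where $v$ is pulled back as a one-form.

### 1.3 New results

**Theorem A.**

1. Every potential of $Y$ converges absolutely for $(\operatorname{Im}t)^2>1$ and continues meromorphically to $\mathcal T$. Its poles lie on $\mathcal H$ and have order at most its weight.
2. For every $\gamma\in\Gamma$,
$$\gamma^*\Omega=\Omega[c_\gamma],\qquad c_\gamma=-\frac1{4\pi i}\nabla\log j(\gamma,t).$$

The one-form $\nu=\operatorname{Im}t/(4\pi(\operatorname{Im}t)^2)$ satisfies $\gamma^*\nu=\nu-c_\gamma$. Hence $\Omega[\nu]$ is an almost holomorphic, tensor-valued modular form with constant term $\Omega$, and (2) is its holomorphic anomaly equation. Its part of degree $d$ in $\nu$ has poles of order at most $k-d$.

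This proves the conjecture of [OW] for descendent potentials, including the logarithmic pole condition. A stronger, cycle-valued form is also conjectured there. We obtain that form only after pairing with tautological classes.

Let $\omega\in H^2(Q)$ pull back to the point class of $E$. For $g\ge2$ put
$$F_g(t,u)=\sum_{\beta,d}N^Q_{g,(\beta,d)}\,q^\beta e(du),$$
where $d$ is the degree against $\omega$. By [MP2, Ob], the genus one potential, including its linear term, is $F_1=-\frac12\log\Phi(t)-12\log\eta(u)$. Write $D=\frac1{2\pi i}\partial$, let $D_a,D^a$ refer to dual bases of $L$, and let $G_2=-\frac1{24}+\sum\sigma_1(n)e(nu)$.

**Theorem B.** Let $g\geq 2$.

1. $F_g$ is a finite sum $\sum_i f_i(u)h_i(t)$. Each $f_i$ is a quasimodular form of weight $2g-2$ for $SL_2(\mathbb Z)$. Each $h_i$ is a quasimodular form of weight $2g-2$ for $\Gamma$, with poles only on $\mathcal H$, of order at most $2g-2$. The series $F_g$ converges for $\operatorname{Im}u>0$ and $(\operatorname{Im}t)^2>1$.
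2. Let $\mathcal L_vF_g$ be the term linear in $\nu$ in the completion of $F_g$, evaluated at $v$. Then
$$\frac{\partial F_g}{\partial G_2}=\sum_a\Big(D_aD^aF_{g-1}+\sum_{i=1}^{g-1}D_aF_i\,D^aF_{g-i}\Big),$$
$$\mathcal L_vF_g=2D_vD_uF_{g-1}+2\sum_{i=1}^{g-1}D_vF_i\,D_uF_{g-i}.$$

Thus the lower genera determine $F_g$ up to an element of the finite-dimensional space
$$\mathrm{Mod}_{2g-2}(SL_2(\mathbb Z))\otimes\Phi^{2-2g}\,\mathrm{Mod}_{10g-10}(\Gamma).$$

### 1.4 Method

The quasi-Jacobi property alone cannot give Theorem A, since it allows essential singularities along $\mathcal H$. This divisor is not visible at the large volume point of $Y$, but it is visible at the other zero-dimensional cusp.

In §3 we identify the expansion at that cusp with the Gromov–Witten theory of an orbifold carrying a gerbe. There $\mathcal H$ corresponds to a contractible rational curve. In §4 we control the dependence on that curve by localization on a blowup. This is modelled on the master spaces of [CGL] and [Ir]. In §5 we deduce convergence by Pollack's method [Po]. Section 6 treats $Q$.

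## 2. Fourier–Jacobi expansions

Write $L=\mathbb Zs\oplus\mathbb Zf\oplus E_8(-1)$ with $s^2=f^2=0$ and $s\cdot f=1$, and write $t=\tau s+\sigma f+x$. A matrix $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb R)$ acts by
$$(\tau,x,\sigma)\mapsto\Big(\frac{a\tau+b}{j},\ \frac xj,\ \sigma+\frac{cx^2}{2j}\Big),\qquad j=c\tau+d.$$
This action comes from an isometry of $M_{\mathbb R}$, since
$$jZ(\gamma t)=\big(c\tau+d,\ (a\tau+b)s+(d\sigma+\tfrac c2t^2)f+x,\ at^2+2b\sigma\big).\tag{3}$$
In particular $\Gamma_0(2)\subset\Gamma$. We use the following results of [Ob].

**(O1)** $\Omega$ is invariant under $O^+(L)$ (Corollary 3.4). It is supported on $\mathcal C$, because a generic $Y$ has no negative curves.

**(O2)** Define the vector $A$ by $A\cdot D=\Omega_{1,1}(1;D)$. Then $A=-\frac1{16\pi i}\nabla\log\Phi$ (Corollary 1.2).

**(O3)** The coefficient of $e(m\sigma)$ in a potential is a quasi-Jacobi form of index $m$ for $\Gamma_0(2)\ltimes E_8^2$, with poles allowed at the cusps. Its Jacobi weight is $2g-2+\sum\mathsf w(a_i)$, where $\mathsf w$ is $0$ on $1,f$, is $1$ on $E_8$, and is $2$ on $s,\mathrm{pt}$. The anomaly operator $d/dG_2$ acts as $\mathcal L_f$. The elliptic anomaly operator $\xi_\lambda$ acts on the insertions by the derivation
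$$t_\lambda(D)=(f\cdot D)\lambda-(\lambda\cdot D)f$$
(Theorem 4.3 and Corollaries 4.4, 4.5).

The completion of a quasi-Jacobi form $\phi$ is $\hat\phi=\exp(\nu_0\frac d{dG_2}+\xi_\lambda)\phi$, where $\nu_0=1/(8\pi\operatorname{Im}\tau)$ and $\lambda=\operatorname{Im}x/\operatorname{Im}\tau$. Let $\phi|\gamma$ denote the constant term, in $\nu_0$ and $\lambda$, of the Jacobi slash of $\hat\phi$ by $\gamma$. This operation is a ring homomorphism that commutes with the anomaly operators. Applying it to every coefficient defines $\Omega|\gamma$.

**Lemma 2.1.** For $\gamma\in SL_2(\mathbb R)$ we have $\gamma^*\Omega=(\Omega|\gamma)[c_\gamma]$ as formal series in $e(\sigma)$.

*Proof.* The map $\gamma$ sends $\nu_0$ to $j^2\nu_0+cj/4\pi i$, and $\lambda$ to $j\lambda-cx$. Substitute the values that make both expressions zero. This shows that the ordinary slash of $\phi$ equals
$$\exp\Big(-\frac{c}{4\pi ij}\frac d{dG_2}+\xi_{cx/j}\Big)(\phi|\gamma).$$
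Differentiating the action gives $\rho_\gamma=e^{-t_{cx/j}}j^{-\mathsf w}$ composed in the order in which $e^{-t_{cx/j}}$ is applied first. Also $c_\gamma=-cf/4\pi ij$. Now use (O3). ∎

Formula (2) gives $\mathcal L_vA=(2-2\cdot\frac{12}{24})v=v$. Therefore
$$\Omega^\natural:=\Omega[-A]$$
does not change when $\Omega$ is replaced by $\Omega[v]$. By Lemma 2.1,
$$\gamma^*\Omega^\natural=(\Omega|\gamma)^\natural.\tag{4}$$
In particular $\Omega^\natural$ is formally invariant under $\Gamma_0(2)$.

## 3. The geometry at the other cusp

Let $R\to\mathbb P^1$ be a generic rational elliptic surface, with fibre class $F$ and zero section $B$. Put $W=B+F/2$. Identify $H^*(Y,\mathbb Q)$ with $H^*(R,\mathbb Q)$ by $s\mapsto2W$, $f\mapsto F/2$, and the identity on $1$, $\mathrm{pt}$ and $E_8(-1)$.

Choose two fibres $E_1,E_2$ over a small disc containing no critical value. Let $Y^\vee$ be the square root stack of $R$ along $E_1+E_2$. It is the stack quotient of the K3 double cover of $R$ branched along these fibres.

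In this section $E$ denotes a smooth fibre. The double cover defines a compactly supported class $\mathsf e\in H^1_c(-,\mathbb Z/2)$ on the orbifold disc. Choose a nonzero $\mathsf b\in H^1(E,\mathbb Z/2)$, represented away from the origin. Extending $\mathsf e\cup\mathsf b$ by zero defines a $\mu_2$-gerbe on $Y^\vee$, which is trivial near $B$.

We use Gromov–Witten theory twisted by this gerbe. A map with no stacky markings is counted with the sign obtained by evaluating the gerbe on it. By [TT, Theorem 1.1], such a theory is, up to normalization, a direct summand of the ordinary theory of the gerbe. So the CohFT axioms, localization, degeneration [AF] and quantum Riemann–Roch [Ts] apply.

The twisted sectors $E_i$ carry the nontrivial local system $\mathsf b$, whose cohomology vanishes. We therefore obtain a CohFT $\Omega^\vee$ on $H^*(R)$. It has the same virtual dimensions as $Y$. Its genus zero part is classical, because genus zero maps lift to the K3 surface, where the virtual class vanishes on every component of nonzero degree.

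**Proposition 3.1.** Let $S=\left(\begin{smallmatrix}0&-1/2\\2&0\end{smallmatrix}\right)$. Then $\Omega|S=\Omega^\vee$.

*Proof.* It suffices to compare descendent potentials. The matrix $S$ is the standard inversion in the variable $2\tau$. So $|S$ fixes $\phi(x,2\tau)$ whenever $\phi$ has level one. It sends a level one quasimodular form $\phi(\tau)$ of weight $\kappa$ to $2^\kappa\phi(4\tau)$.

*The degenerations.* By [Ob, §4.5], $Y$ degenerates to $R\cup_EK$, where $K=(\mathbb P^1\times E)/\mathbb Z_2$. The involution is nontrivial on $\mathbb P^1$ and is a translation on $E$.

Letting $E_1$ and $E_2$ collide degenerates $Y^\vee$ to $R\cup_EK^\vee$, where $K^\vee=[\mathbb P^1/\mathbb Z_2]\times E$. The gerbe is supported on $K^\vee$. Identify the cohomology of both caps with $H^*(\mathbb P^1\times E)$ by pullback.

*Absolute theories of the caps.* The surface $K$ deforms to $\mathbb P^1\times E'$, where $E'$ is the quotient of $E$ by the translation. By the product formula and [OP1], its connected genus $g$ series are level one quasimodular forms in $\tau$ of weight $2g-2+\delta$. Here $\delta$ is the total real degree of the insertions along $E$. Thus $|S$ replaces $\tau$ by $4\tau$ and multiplies by $2^{2g-2+\delta}$.

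Let $\tilde E\to E$ be the double cover defined by $\mathsf b$. In the twisted theory of $E\times B\mathbb Z_2$, a map $\varphi:C\to E$ has weight
$$\tfrac12\sum_{P\in H^1(C,\mathbb Z/2)}(-1)^{P\cup\varphi^*\mathsf b}.$$
For nodal $C$ the weight is the same as for a smoothing. It is $2^{2g-1}$ if $\varphi$ lifts to $\tilde E$, in which case there are two lifts. Otherwise it is zero. So this CohFT is $2^{2g-2}$ times that of $\tilde E$, and it has no twisted states.

Now $K^\vee$ is the projectivization of $\mathcal O\oplus\mathrm{sign}$ over $E\times B\mathbb Z_2$. Localization and quantum Riemann–Roch express its theory through that of the base. The sign bundle has zero rational Chern class, and stacky nodes contribute nothing. The formula is therefore the same as for the trivial bundle. Hence the theory of $K^\vee$ is $2^{2g-2}$ times that of $\mathbb P^1\times\tilde E$.

Degree one on $\tilde E$ has Novikov weight $e(4\tau)$. Pullback along the degree four isogeny $\tilde E\to E'$ multiplies $H^i$ by $2^i$, up to an element of $SL_2(\mathbb Q)$, under which the invariants are unchanged. So $|S$ takes the absolute series of $K$ to those of $K^\vee$.

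*Relative theories of the caps.* Degeneration to the normal cone of $E$ gives a triangular system that determines the relative series of a cap from its absolute series [MP1, Theorem 2]. The coefficients are relative series of $\mathbb P^1\times E$, and they are the same for both caps. They have level one in $2\tau$ [OP2, §5], so $|S$ fixes them. The series of $(K,E)$ are quasimodular [Ob, Remark 4.10]. By uniqueness, $|S$ takes them to those of $(K^\vee,E)$.

*Gluing.* The formula of [Ob, §4.5.4] writes the series of $Y$ as sums of products of series of $(K,E)$ and modified series of $(R,E)$. The series $\phi$ of $(R,E)$ have level one. The modified series is the constant term of the Heisenberg translate $\hat\phi(x,2\tau)|[\alpha_0,0]$, for a fixed $\alpha_0\in E_8$.

Since $[\alpha_0,0]S=[0,-\alpha_0/2]$, the operation $|S$ takes the modified series to $\phi(x-\alpha_0/2,2\tau)$. So it takes the formula for $Y$ to the degeneration formula for $Y^\vee$, with $x$ shifted by $-\alpha_0/2$. Finally, the completed series of $Y$ are invariant under $[\alpha_0,0]$ by (O3). Thus $\Omega|S$ is invariant under this shift, and the shift can be removed. ∎

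## 4. Uniform rationality along a section

Let $R\to\bar R$ contract $B$ to a point $x_0$, so that $\bar R$ is a del Pezzo surface of degree one. Write curve classes as $\beta+mB$, with $\beta$ pulled back from $\bar R$, and put $b=q^B$.

Let $\mathcal A$ be the ring of series $\sum_\beta q^\beta f_\beta(b)$, summed over effective classes of $\bar R$, such that all $(1-b^4)^Nf_\beta$ are Laurent polynomials for some $N$ **independent of $\beta$**. Rational functions are expanded at $b=0$. The reflection $r_B(D)=D+2(D\cdot B)B$ acts on $H^*(R)$, and it acts on $\mathcal A$ by $b\mapsto1/b$.

**Proposition 4.1.** Every potential of $\Omega^\vee$ lies in $\mathcal A$. It is invariant under the simultaneous action of $r_B$ on $\mathcal A$ and on the insertions. If it has weight $k$, every $f_\beta$ has a pole of order at most $k$ at $b=1$.

The proof occupies the rest of this section.

### 4.1 The master space

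Let $\mathcal W$ be obtained from $\mathrm{Bl}_{(x_0,0)}(\bar R\times\mathbb A^1)$ by taking square roots along the proper transforms of $E_1\times\mathbb A^1$ and $E_2\times\mathbb A^1$. The gerbe extends to $\mathcal W$, because it is trivial near $B$.

Let $-h$ be the exceptional divisor. Then $c_1(\mathcal W)=h$. The curve classes are those of $R$, with $B$ the class of a line in the exceptional plane. On $\mathcal W$ we call its Novikov variable $w$.

Let $\mathbb C^*$ scale $\mathbb A^1$, and set the equivariant parameter equal to $1$. The fixed locus $\mathcal Z$ has two components:

- $Y^\vee$, where $h=-B$ and the normal bundle has Euler class $1+h$;
- a point $o=B(\mathbb Z/2)^2$, where $h=-1$.

Its state space is $H_{\mathcal Z}=H^*(R)\oplus\mathbb C[(\mathbb Z/2)^2]$. Let $g_1,g_2$ be the two reflections at $o$, and let $c=g_1g_2$. Let $o_\pm$ and $o'_\pm$ be unit vectors proportional to $1\pm c$ and $g_1(1\pm c)$. Below, $D$ denotes a divisor class pulled back from $\bar R$.

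**Lemma 4.2.** In each equivariant potential of $\mathcal W$, the coefficient of $q^\beta$ lies in $w^N\mathbb C[w^{-1}]$, with $N$ independent of $\beta$.

*Proof.* For fixed $\beta$, effectivity bounds $m$ below. Compactify $\mathbb A^1$ to $\mathbb P^1$, and consider classes of degree zero over $\mathbb P^1$. The new fixed locus contributes only when $m=0$. After multiplication by powers of the equivariant parameter, the insertions extend to equivariant classes on the compactification. The virtual dimension is $m$ plus a constant. An equivariant integral over a proper space vanishes when the degree of the integrand is less than the dimension. This bounds $m$ above. ∎

### 4.2 Localization

Let $J$ be the small $J$-function of $\mathcal W$, including the prefactor $w^{h/z}$. Let $\mathbb S(z)a=z\partial_aJ$ be the fundamental solution. We restrict these to $\mathcal Z$ and expand each Novikov coefficient at $z=0$.

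Let $\Lambda(z)$ be the quantum Riemann–Roch operator for the inverse Euler class of the normal bundle [CG, Ts]. It is independent of $w$. At $o$ it is diagonal in the sectors, with equal entries on $g_1$ and $g_2$. On $Y^\vee$ it is the Stirling expansion of
$$\sqrt{z/2\pi}\;\Gamma\big(1+\tfrac{1+h}z\big)\,z^{(1+h)/z}.$$
We ignore scalar factors $e^{\mathrm{const}/z}$, which do not affect CohFTs.

There are a vector $\theta\in H_{\mathcal Z}$ and a symplectic $P(z)$, both depending on the Novikov variables, such that
$$\Lambda^{-1}\mathbb S=e^{\theta/z}P(z),\qquad\Omega^{\mathcal W}=P^\#\Omega^\flat.\tag{5}$$
Here $\Omega^\flat$ is the theory of $\mathcal Z$, shifted to $\theta$ and then translated by $z(1-P(-z)1)$. Shift and translation mean summing over additional markings that carry these classes.

This is Givental's localization formula, in the form of [CGT, §§2.2, 3]. That paper treats toric bundles, so we recall why the formula holds here.

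A fixed stable map consists of stable maps to $\mathcal Z$ and covers of lines joining $o$ to $B$. The tangent weights of these lines have a constant sign at each fixed component, so no smoothing of an attaching node is invariant. Localization is therefore a graph sum whose vertices carry the Euler-twisted theory of $\mathcal Z$.

Group the graphs by their stabilization. The discarded pieces are genus zero trees of three kinds: unmarked tails, legs, and chains joining two half-edges. The same trees occur in the genus zero localization formulas, which say the following.

- The point of the twisted Lagrangian cone of $\mathcal Z$ whose input is the sum of tails is $-zJ(-z)$.
- The tangent vector there whose positive part is the sum of legs marked by $a$ is $\mathbb S(-z)a$.
- The sum of chains, extended to tangent vectors in both factors, is the two-point function of $\mathcal W$ minus that of $\mathcal Z$.

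Now convert descendents to ancestors at each vertex. This applies the inverse fundamental solution of $\mathcal Z$ to these tangent vectors. A two-point function equals $(\Delta-(\mathbb S(-z)\otimes\mathbb S(-z'))\Delta)/(z+z')$, so the chains become the edge term (1). Quantum Riemann–Roch removes the Euler twist. The genus zero theory of $\mathcal Z$ is classical, so its fundamental solution is $e^{\theta/z}$. This gives (5).

### 4.3 Computation of $P$

By localization, the genus zero invariants of $\mathcal W$ vanish for $\beta\ne0$. The remaining curves lie in the exceptional divisor. They are counted by the total space of $\mathcal O(-1)$ over a toric root stack of $\mathbb P^2$. The toric mirror theorem [CCIT] gives
$$J=w^{h/z}\sum_{m\ge0}w^m\,\frac{\prod_{i=0}^{m-1}(-h-iz)}{\prod_{0<i\le m/2,\ i-m/2\in\mathbb Z}(h/2+iz)^2\ \prod_{i=1}^m(1+h+iz)}\;\mathbf 1_{c^m}.\tag{6}$$
For $m>0$, the factor $-h$ is the pushforward from the exceptional divisor. These terms are $O(z^{-3})$, so there is no mirror map in (6).

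Define $b=b(w)=w+w^3+\cdots$ and $\chi$ by
$$w=\frac b{1+b^2},\qquad \chi=w\partial_w\log b=\frac{1+b^2}{1-b^2}=(1-4w^2)^{-1/2}.$$
Then $w\partial_w\chi=\chi^3-\chi$ and $1\mp2w=(1\mp b)^2/(1+b^2)$.

**The component $Y^\vee$.** Only even $m=2d$ contribute. Put $\delta=h/z$, so that $\delta^3=0$. Lagrange inversion gives
$$b^\delta=\sum_d w^{2d+\delta}\frac{(\delta)_{2d}}{d!\,(1+\delta)_d}=\sum_dw^{2d+\delta}\frac{(\delta)_{2d}}{(1+\delta/2)_d^2}.$$
The second equality holds because, for $d>0$, the numerator is divisible by $\delta$ and the denominators agree modulo $\delta^2$.

The right side is (6) without the last product in its denominator. Apply Hankel's integral for $1/\Gamma$ to that product. It shows that $\Lambda^{-1}J|_{Y^\vee}$ is the normalized stationary phase expansion at $p=1$ of
$$\int e^{(p-\log p)/z}\,\phi(w/p)\,\frac{dp}p,\qquad\phi=b^{h/z}.\tag{7}$$

Write $\log b(w/(1+y))=\log b+\sum_{i\ge1}\ell_iy^i$. Then $\ell_1=-\chi$, and $\ell_i$ is an odd polynomial in $\chi$ of degree at most $2i-1$. Let $\langle\ \rangle$ be the formal Gaussian average with $\langle y^2\rangle=-z$. Then (7) becomes
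$$b^{h/z}\Big\langle\frac1{1+y}\exp\frac{y-\log(1+y)-y^2/2+h\sum\ell_iy^i}{z}\Big\rangle.\tag{8}$$
The only negative power of $z$ in this average is $-\chi^2h^2/2z$. Hence
$$\theta|_{Y^\vee}=h\log b-\tfrac12\chi^2h^2.$$
In particular, $b(w)$ is the Novikov variable of $B$ in $\Omega^\flat$. Moreover $P(z)1|_{Y^\vee}$ has coefficients in $\mathbb C[\chi,h]$, equals $1$ modulo $(h,z)$, and is invariant under $(\chi,h)\mapsto(-\chi,-h)$.

**The point $o$.** Put $\vartheta=zw\partial_w$. By (6), $J|_o$ is annihilated by
$$\vartheta^2(\vartheta+1)(\vartheta+1-z)-4w^2\vartheta(\vartheta+z).\tag{9}$$
The same holds for the $o_\pm$-components of $\Lambda^{-1}J$. Their exponents $\theta_\pm$ satisfy $w\partial_w\theta_\pm=-1$ at $w=0$, and they are exchanged by $w\mapsto-w$. The symbol of (9) then forces, after labelling,
$$w\partial_w\theta_\pm=-1\pm2w.$$
These are simple roots of the symbol. So a formal solution with either exponent is unique up to a series in $z$ with constant coefficients.

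Integration by parts shows that (7) solves (9) whenever $\vartheta^2\phi=4w^2\vartheta(\vartheta+z)\phi$. This equation holds for $\phi=\log(\pm b)$. Substituting $p=\pm2w(1+y)$ gives the formal solutions
$$e^{\theta_\pm/z}\int_0\exp\frac{-(1\mp2w)y+y-\log(1+y)}{z}\ \frac{\operatorname{arccosh}(1+y)}{1+y}\,dy,$$
expanded termwise at $y=0$. Therefore the $o_\pm$-component of $P(z)1$ is
$$c_\pm(z)\,(1\mp2w)^{-3/2}\Big(1+\sum_{i\ge1}z^ir_i\big((1\mp2w)^{-1}\big)\Big).\tag{10}$$
Here $r_i$ is a polynomial of degree at most $2i$, and $c_\pm\in\mathbb C[[z]]^\times$.

**The other columns.** The divisor equation gives $\mathbb SD=D$. A path of nodes in a reflection sector cannot pass through $Y^\vee$, which has no twisted states. So $\mathbb S$ has only poles at $z=0$ on $o'_\pm$, and it acts there by $e^{\theta_\pm/z}$. Thus $P$ multiplies $D$ and $o'_\pm$ by units of $\mathbb C[[z]]$.

Put $e_i=(\vartheta+h\star)^i1$. These vectors are polynomial in $w$ and $z$ by Lemma 4.2, and
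$$Pe_i=(\vartheta+w\partial_w\theta)^iP1.\tag{11}$$
At $z=0$, the determinant of $Pe_0,\dots,Pe_4$ in the basis $1,h,h^2,o_+,o_-$ is a confluent Vandermonde determinant. Up to a nonzero constant, it equals
$$\chi^3\cdot w\,(1-4w^2)^3\cdot(1-4w^2)^{-3/2}=w.$$
Since $P(0)$ is an isometry, $e_0,\dots,e_4$, the $D$'s and $o'_\pm$ form a basis over $\mathbb C[w^{\pm1}][[z]]$. We conclude that $P$ has entries in $\mathbb C[b^{\pm1},(1-b^4)^{-1}][[z]]$, apart from a factor $(1\mp2w)^{1/2}$ in the row $o_\pm$.

### 4.4 Rationality and symmetry

Invert (5) to get $\Omega^\flat=(P^{-1})^\#\Omega^{\mathcal W}$, and insert classes from $H^*(R)$. Each square root occurs twice on an edge and never on a leg. By Lemma 4.2, the resulting potentials lie in $\mathcal A$.

The substitution $b\mapsto1/b$ fixes $w$ and sends $P$ to $r_BP$. So these potentials have the stated symmetry.

On $Y^\vee$, each term of the translation raises the degree on $\overline M_{g,n}$, and so does the shift by $\chi^2h^2$. Therefore the class $\Omega^\flat_{g,n}(a)$ vanishes in degrees below $k(a)=2g-2+\sum\deg a_i$. In degree $k(a)$ it equals $\Omega^\vee_{g,n}(a)$. This proves the first two assertions of Proposition 4.1.

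### 4.5 The order of the pole

Put $\epsilon=1-b$ and $\mathcal O=\mathbb C[[\epsilon]]$. Let $H_+$ be the span of $H^*(R)$, $o_+$ and $o'_+$. Define an order filtration on $H_+\otimes\mathbb C((\epsilon))[[z]]$ by
$$\operatorname{ord}\epsilon=1,\qquad\operatorname{ord}z=4,\qquad\operatorname{ord}H^{2i}(R)=3i,\qquad\operatorname{ord}o_+=\operatorname{ord}o_+'=3.$$
The diagonal has order $6$. The order of a series in the $q^\beta$ is the infimum of the orders of its coefficients.

Let $v_i$ be the $H_+$-component of $Pe_i$. Give $y$ order $2$ in (8). Then (8) and (10) show that $\operatorname{ord}v_0\ge0$. The operator in (11) raises order by at least $2$. Hence $\operatorname{ord}v_i\ge2i$.

At $z=0$, the determinant of $v_0,\dots,v_3$ is a constant times $\chi^3(1-2w)^{3/2}$. This is a unit of $\mathcal O$.

The image under $P$ of the standard $\mathcal O[[z]]$-lattice is self-dual. The $o_-$-component of each of its elements lies in $\mathcal O[[z]]$, so it contains $o_-$. It therefore has the basis $v_0,\dots,v_3$, the $D$'s, $o'_+$, $o_-$, $o'_-$.

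Let $\mathsf g_{ij}(z)=(v_i(-z),v_j(z))$. Then $\operatorname{ord}\mathsf g_{ij}\ge2i+2j-6$. By Cramer's rule, $\operatorname{ord}(\mathsf g(0)^{-1})_{ij}\ge6-2i-2j$. Change the basis $v_i$ by the matrix $(\mathsf g(0)^{-1}\mathsf g(z))^{-1/2}$. This preserves the lattice, the values at $z=0$, and the bounds $\operatorname{ord}v_i\ge2i$. It makes the pairing independent of $z$.

The new basis defines a symplectic $P'$. It is block diagonal for $H_+\oplus H_+^\perp$, and $P^{-1}P'$ has entries in $\mathcal O[[z]]$. By Lemma 4.2,
$$P'^\#\Omega^\flat=(P^{-1}P')^\#\Omega^{\mathcal W}\quad\text{is regular at }\epsilon=0.\tag{12}$$

Write $[\ ]_k$ for the part of degree $k$ on $\overline M_{g,n}$. We claim that, for $n\geq1$ and homogeneous $a_i\in H_+$,
$$\operatorname{ord}\,[\Omega^\flat_{g,n}(a)]_k\ \ge\ 6(g-1)+\sum\operatorname{ord}a_i-4k.\tag{13}$$

On the span of $o_+$ and $o'_+$, the theory is a sum of two rank one theories whose dilaton vector is given by (10). Each class is a constant times $(1-2w)^{3(2g-2+n)/2}$, multiplied by a series in $\kappa$-classes whose degree $k$ part has order at least $-4k$. So (13) holds there.

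On $H^*(R)$ we use induction on $k$, and then descending induction on $\sum\deg a_i$. We may assume $k\ge k(a)$. Take each $a_i$ to be some $h^j$ or some $D$, and insert $v_j$ or $D$ respectively in (12). Put
$$N=6(g-1)+2\sum j+3\,\#\{D\}-4k.$$
Then $N\le3k(a)-4k\le0$. By (12), the degree $k$ part of the whole graph sum has order at least $N$.

An edge term that contributes degree $m$ has a coefficient of order at least $6-4m$. A term containing an edge or a $\psi$-class involves only vertex classes of degree less than $k$. By induction, all such terms have order at least $N$. Hence so does the remaining term, which is $[\Omega^\flat_{g,n}]_k$ evaluated on the $v_j(0)$ and the $D$'s.

The $H^*(R)$-component of $v_j(0)$ is $\chi^jh^j$ plus higher powers of $h$. The higher powers are covered by the descending induction, and the $o_+$-part was treated above. Thus $\chi^{\sum j}[\Omega^\flat_{g,n}(a)]_k$ has order at least $N$. This is (13).

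At $k=k(a)$, the bound (13) reads $\operatorname{ord}\Omega^\vee_{g,n}(a)\ge-k$. The case $n=0$ follows from the dilaton equation. Proposition 4.1 is proved. ∎

## 5. Proof of Theorem A

### 5.1 Three lemmas

**Lemma 5.1.** $\Gamma$ is generated by the translations $L$, the groups $O^+(L)$ and $\Gamma_0(2)$, and the reflection $(r,\beta,n)\mapsto(-n,\beta,-r)$ in $(1,0,1)$.

*Proof.* The stabilizer of $(0,0,1)$ is $L\rtimes O^+(L)$. Let $(r,\beta,n)$ lie in the $\Gamma$-orbit of this vector. Then it is primitive, $\beta^2=rn$, and $r$ or $n$ is odd.

Suppose $r\ne0$, and put $y=\beta/r$. We can translate $y$ so that $|y^2|\le1/2$. This is clear if $y\in L$. Otherwise there is a primitive isotropic $f'$ with $y\cdot f'\notin\mathbb Z$. Arrange $0<|y\cdot f'|\le1/2$, and then add a multiple of $f'$.

Now $|n|\le|r|/2$, and the reflection decreases $|r|$. So we reach $r=0$. Using $O^+(L)$, we may take $\beta=mf$. Then $2m$ and $n$ are coprime. By (3), $\Gamma_0(2)$ moves this vector to $(0,0,1)$. ∎

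**Lemma 5.2.** A set of effective classes of $R$ that is stable under reflection in every section lies in $\mathcal C$.

*Proof.* Choose $\gamma=mW+nF+\alpha$ with $m=\gamma\cdot F\ge0$ minimal in its orbit. Then $\gamma$ meets every section
$$B_\lambda=W+\tfrac12(|\lambda|^2-1)F+\lambda,\qquad\lambda\in E_8,$$
nonnegatively. If $m=0$, this forces $\alpha=0$ and $n\ge0$. If $m>0$, then
$$0\le2m\,\gamma\cdot B_\lambda=\gamma^2+|m\lambda-\alpha|^2-m^2.$$
The covering radius of $E_8$ is $1$, so $\gamma^2\ge0$. ∎

The next argument follows Pollack's strategy of combining reduction theory with a quantitative Sturm bound [Po].

**Lemma 5.3.** Let $G=\sum_{\beta\in L\cap\mathcal C}c(\beta)q^\beta$ be an $O^+(L)$-invariant formal series. Suppose that its Fourier–Jacobi coefficients are Jacobi forms of weight $\kappa+4\ge4$ for $\Gamma_0(2)$, and that $S^*G$ is supported on $\mathcal C$. Then $G$ converges absolutely on $\mathcal T$.

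*Proof.* The zeroth coefficient is a modular form. So $c(\beta)$ grows polynomially in the divisibility of $\beta$ when $\beta^2=0$.

For $m>0$, the theta decomposition of the $m$-th coefficient is a vector $\mathbf h$ with $m^8$ components. It has weight $\kappa$ for a unitary representation of $\Gamma_0(2)$, and it is bounded at both cusps. Its Fourier terms are $c(\beta)e(\tau\beta^2/2m)$ with $\beta\cdot f=m$. In what follows, all constants are independent of $m$.

Fix coset representatives $\gamma_i$ for $\Gamma_0(2)$ in $SL_2(\mathbb Z)$. Let $\mathcal K$ be the union of the images of the segment $[0,2]+i/2$ under the $\gamma_i$, and let $\mu=\max_{\mathcal K}\|\mathbf h\|$. The maximum principle bounds each $\|\mathbf h|\gamma_i\|$ by $C\mu$ on $\operatorname{Im}\tau\ge1/2$. Invariance of $(\operatorname{Im}\tau)^{\kappa/2}\|\mathbf h\|$ then gives
$$\|\mathbf h(\tau)\|\le C\mu\,\big(1+(\operatorname{Im}\tau)^{-\kappa}\big).$$

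Let $\mathbf a_l$ be the vector of Fourier coefficients with exponent in $[l,l+1)$. Parseval's identity gives $\|\mathbf a_l\|\le C\mu(1+l)^\kappa$. On the other hand, $\mu\le\sum_l\|\mathbf a_l\|e^{-2\pi ly_0}$, where $y_0=\min_{\mathcal K}\operatorname{Im}\tau$. For a fixed large $l_0$, the terms with $l\ge l_0$ sum to at most $\mu/2$. Hence $\mu\le2\sum_{l<l_0}\|\mathbf a_l\|$. For $\beta\cdot f=m$ we obtain
$$|c(\beta)|\le Cm^4(1+\beta^2)^\kappa\max\{|c(\beta')|:\ \beta'\cdot f=m,\ \beta'^2<2l_0m\}.$$

If $\beta^2>0$, we can use $O^+(L)$ to arrange $m\le\sqrt{\beta^2}$ [CD, Corollary 2.7.1]. Let $\mathsf M(N)$ be the maximum of $1$ and the $|c(\beta)|$ with $0<\beta^2\le N$. It is finite, because there are finitely many orbits of each norm. We have shown that
$$\mathsf M(N)\le CN^a\,\mathsf M(2l_0\sqrt N)$$
for some $a$. Iterating shows that $\mathsf M$ grows polynomially, which gives convergence. ∎

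### 5.2 Meromorphic continuation

Fix $\alpha$ and the insertions of $1$ and $\mathrm{pt}$ in a potential of $\Omega^\natural$. Letting its $l$ divisor insertions vary gives a formal covariant tensor $T$ of rank $l$. Let $k$ be its weight.

By (4) and Propositions 3.1 and 4.1, the tensor $S^*T$ has components in $\mathcal A$ and is $r_B$-invariant. By homogeneity of $\Omega[-A]$, its poles at $b=1$ have order at most $k$.

We have $b=e(\sigma/2-\tau)$. By (3), $S$ maps the hyperplane $\sigma-2\tau=a/2$ to the locus $t^2+1=a\tau$, which is $(2,af,2)^\perp$. Two facts follow.

- $Sr_BS^{-1}$ is the reflection in $(1,0,1)$.
- $S$ maps $\{b^4=1\}$ into $\mathcal H\cup\mathcal H_8$. Here $\mathcal H_d$ is the locus orthogonal to a primitive vector of norm $-d$ that pairs evenly with $M$.

Choose a nonzero modular form $\Psi$ for $\Gamma$ that vanishes on $\mathcal H\cup\mathcal H_8$. Choose modular forms $\phi_0,\dots,\phi_{10}$ of equal weight with algebraically independent ratios. Put $\zeta_i=\phi_0^2\nabla(\phi_i/\phi_0)$. These are holomorphic modular vector fields. By the Koecher principle, their expansions and those of $\Psi$ are supported on $\mathcal C$ at both cusps.

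For large $N$, consider the scalar formal series
$$G=\Psi^N\,T(\zeta_{i_1},\dots,\zeta_{i_l}).$$
Every $q^\beta$-coefficient of $S^*\Psi$ is a Laurent polynomial in $b$ divisible by $1-b^4$. So the coefficients of $S^*G$ are Laurent polynomials, and $S^*G$ is $r_B$-invariant as a Fourier series.

The series $S^*G$ is also invariant under the conjugates of the translations $x\mapsto x+\lambda$. These are the Mordell–Weil translations of $R$, which permute the sections transitively. By Lemma 5.2, $S^*G$ is supported on $\mathcal C$. By Lemma 5.3, $G$ converges. By Lemma 5.1, it is a modular form for $\Gamma$.

Put $\Theta=\Psi^N\det(\zeta)^l$. By Cramer's rule, $\Theta T$ is the expansion of a holomorphic tensor. Dividing by $\Theta$ defines a $\Gamma$-invariant meromorphic tensor $\tilde T$, which is independent of all choices.

### 5.3 The poles

Let $\varrho$ be a primitive lattice vector in the interior of $\mathcal C$, at either cusp. It defines a boundary divisor in a toroidal partial compactification. A series supported on $\mathcal C$ defines an element of the completed local ring at every point of this divisor. By faithful flatness of completion, divisibility of analytic germs can be tested in that ring.

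Apply this at the first cusp. It shows that $\tilde T$ is holomorphic near each such boundary divisor, with expansion $T$. A divisor $\{\beta\cdot t=0\}$ with $\beta^2<0$ meets the boundary divisor of any such $\varrho\in\beta^\perp$. So it is not a pole of $\tilde T$.

Every primitive vector that pairs evenly with $M$ is $\Gamma$-equivalent to some $(0,\beta,0)$ [Ob, Corollary 3.11]. Hence $\tilde T$ has no pole along $\mathcal H_4$ or $\mathcal H_8$.

The ramification divisors of $\mathcal T\to\mathcal T/\Gamma$ are the mirrors of reflections, namely $\mathcal H\cup\mathcal H_4$. Given an irreducible divisor not contained in $\mathcal H\cup\mathcal H_4\cup\mathcal H_8$, the Baily–Borel theorem lets us choose $\Psi$ and the $\phi_i$ so that $\Theta$ does not vanish on it. Thus all poles lie on $\mathcal H$.

Now apply the divisibility argument at the second cusp to $(1-b)^kS^*T$. Take $\varrho$ proportional to $-K_{\bar R}$, and a boundary point with $b=1$. It shows that the pole along this component of $\mathcal H$ has order at most $k$. All components of $\mathcal H$ are $\Gamma$-equivalent, again by [Ob, Corollary 3.11].

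Finally, $\Omega=\Omega^\natural[A]$. By (O2), $A$ has a simple pole along $\mathcal H$ and satisfies $\gamma^*A=A+c_\gamma$. This gives the continuation, the pole bound and the transformation law of Theorem A.

It remains to determine a domain of convergence. A vector $(r,\beta,n)$ of norm $-2$ has $rn=\beta^2+1$, so $r$ is odd. Its divisor is $(t-\beta/r)^2=-1/r^2$. On this divisor, $\operatorname{Re}(t-\beta/r)$ is orthogonal to $\operatorname{Im}t$ and so has nonpositive square. Hence $(\operatorname{Im}t)^2\le1$ there. The potentials are therefore holomorphic on the tube $(\operatorname{Im}t)^2>1$, and their Fourier series converge absolutely on it. ∎

## 6. Proof of Theorem B

### 6.1 A product formula

Let $\mathcal R_{g,n}$ be the stack of stable curves with an étale double cover and a lift of each marking. It is étale over $\overline M_{g,n}$. For a variety $V$ with an involution, equivariant maps from these covers define classes
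$$\tilde\Omega^V_{g,n}:H^*(V)^{\otimes n}\to H^*(\mathcal R_{g,n}).$$
They satisfy the splitting axiom with the diagonal of $V$. For $V=X$ they have compact support, because the involution is free.

Behrend's product formula [Be] holds over $\mathcal R_{g,n}$. Indeed, étale covers are trivial on rational trees, so stabilization on $\mathcal R_{g,n}$ is the étale base change of the usual stabilization. Thus
$$F_g=\int_{\mathcal R_g}\tilde\Omega^X_g(t)\cup\tilde\Omega^E_g(u).\tag{14}$$

### 6.2 The variable $u$

Present $X$ as an intersection of three quadrics $A_i(x)+B_i(y)=0$ in $\mathbb P^5$, with involution $(x,y)\mapsto(x,-y)$. Degenerate it to $x_i^2=y_i^2$, $i=1,2,3$. This is a union of eight planes. The involution acts freely on it and fixes none of the planes. So the double cover splits over each component of the quotient.

Specialize the cycle $[\overline M_g(Y,\beta)]^{\rm vir}$ in the proper family of spaces of stable maps. It follows that each coefficient of $\tilde\Omega_g^X$ is homologous to a cycle pushed forward from strata on which the cover is trivial at every vertex.

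On such a stratum, $\tilde\Omega^E_g$ is a product of ordinary Gromov–Witten classes of $E$. They are contracted along each edge with the diagonal or with the graph of $-1$. By [OP1, Theorems 2 and 3], the classes $\mathcal C_g(a_1,\dots,a_n)$ of $E$ are quasimodular of weight $2g-2+\sum\deg_{\mathbb R}a_i$, and
$$\frac{\partial\mathcal C_g(a)}{\partial G_2}=\mathcal C_{g-1}(a,1,1)+\sum\mathcal C_{g_1}(a_I,1)\,\mathcal C_{g_2}(a_J,1)-2\sum_i\Big(\int_Ea_i\Big)\psi_i\,\mathcal C_g(\dots,1,\dots).\tag{15}$$
Hence each $q^\beta$-coefficient of $F_g$ is quasimodular of weight $2g-2$.

Moreover, on each of these strata,
$$\frac{\partial\tilde\Omega_g^E}{\partial G_2}=\tilde\Omega^E_{g-1}(1,1)+\sum_{g_1+g_2=g}\tilde\Omega^E_{g_1}(1)\,\tilde\Omega^E_{g_2}(1),$$
where the right side is pushed forward from the preimages of the boundary divisors. To see this, pull the right side back to the stratum. We get the first two terms of (15) at every vertex, and a self-intersection term $-2(\psi+\psi')\,1\otimes1$ on every edge. The latter terms are the last term of (15), because $-1$ acts trivially on even cohomology.

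Now pair with $\tilde\Omega^X_g$, and use the splitting and divisor axioms. The terms with a unit insertion vanish. This proves the first anomaly equation.

### 6.3 The variable $t$

Call a class on $\mathcal R_{g,n}$ *elementary* if it is the pullback of a tautological class, or the restriction of such a pullback to a component on which the cover is trivial. Call a class *stratal* if it is a linear combination of gluing pushforwards of products of elementary classes.

**Lemma 6.1.** Every coefficient of $\tilde\Omega^E_g$ is stratal.

*Proof.* We adapt the induction of [FP]. The pair $(E,-1)$ degenerates to two copies of $(\mathbb P^1,\,y\mapsto-y)$, glued at $\{\pm1\}$. So it suffices to treat the relative classes of one copy.

Let $C_{g,d}(\mu)$ be the connected relative class with marked contacts of orders $\mu_1,\dots,\mu_l$, lifted to lie over $+1$. All other contacts are simple and unmarked. Unstable classes are treated as numbers.

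By localization and Grothendieck–Riemann–Roch, the absolute descendent classes of $[\mathbb P^1/\mathbb Z_2]$ restrict to elementary classes on $\mathcal R_{g,l}$. Take the class with insertions $\psi_i^{\mu_i-1}\mathrm{ev}_i^*(\mathrm{pt})$. Degenerate to the normal cone of $\{\pm1\}$, placing the point on the bubble at $+1$. The cover is trivial over the bubble, and the bubble classes are tautological by [FP].

By induction on $(d,g)$, we need only consider terms with a relative component of full degree and genus. In such a term, every bubble component is rational and has one contact. If it has contact order $m$ and carries the markings $I$, it contributes only when
$$\sum_{i\in I}(\mu_i-1)\le m-1.$$
If $I$ is empty, it contributes only when $m=1$.

So one term is a nonzero multiple of $C_{g,d}(\mu)$. Every other term has a larger value of $\sum(\mu_i-1)$, or the same value and fewer marked contacts. Descending induction on this sum, followed by induction on $l$, finishes the proof. ∎

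Extend $U_v$ by zero on the anti-invariant cohomology of $X$. Define $\tilde\Omega^X[v]$ by Givental's graph sum on the preimages of the boundary strata. It satisfies the splitting axiom, and it pushes forward to $\Omega[v]$.

On the components with trivial cover, $\tilde\Omega^X$ is the classical CohFT of the K3 surface. This theory is unchanged by $[v]$. Indeed, its classes have degree $0$, so their variations (2) have degree $1$. By the unit axiom, the variations are pulled back from $\overline M_{0,3}$ or $\overline M_{1,1}$. They vanish on the first for dimension reasons. On the second they are proportional to $2-2\chi(X)/24=0$.

Define
$$\hat F_g(t,u;v)=\int_{\mathcal R_g}\tilde\Omega^X_g[v]\cup\tilde\Omega^E_g .$$
By Lemma 6.1, each $e(du)$-coefficient is a finite sum over graphs. The vertices carry potentials of $\Omega[v]$ or classical K3 tensors, and the edges carry the diagonal of $X$.

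Let $\rho_\gamma$ act on the anti-invariant cohomology by $j^{-1}$. By Theorem A, all vertex tensors are $\Gamma$-invariant at $v=\nu$. Their contraction therefore has weight
$$\sum_{\text{vertices}}(2g_i-2)+2\,\#\{\text{edges}\}=2g-2.$$
The weights of the vertex potentials also add up to $2g-2$. So each $e(du)$-coefficient of $F_g$ is a quasimodular form with poles of order at most $2g-2$ on $\mathcal H$, and it converges for $(\operatorname{Im}t)^2>1$.

By §6.2, we can write $F_g=\sum f_i(u)h_i(t)$, where the $f_i$ form a basis of the quasimodular forms of weight $2g-2$. Each $h_i$ is a finite linear combination of $e(du)$-coefficients of $F_g$. This proves part 1.

Finally, the splitting axiom for $\tilde\Omega^E$ gives
$$\hat F_g=\int_{\overline M_g}(e^{2z\,U_v\otimes1})^\#\Omega^Q_g.$$
The operator $U_v\otimes1$ corresponds to the bivector $(v\otimes1+1\otimes v)(\omega\otimes1+1\otimes\omega)$. Take the term linear in $v$. The terms with a unit insertion vanish, and the divisor equation turns the remaining terms into
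$$\mathcal L_vF_g=2D_vD_uF_{g-1}+2\sum_{i=1}^{g-1}D_vF_i\,D_uF_{g-i}.\qquad∎$$

## References

[AF] D. Abramovich, B. Fantechi, *Orbifold techniques in degeneration formulas*, Ann. Sc. Norm. Super. Pisa 16 (2016).

[BCOV] M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, *Kodaira–Spencer theory of gravity and exact results for quantum string amplitudes*, Comm. Math. Phys. 165 (1994).

[Be] K. Behrend, *The product formula for Gromov–Witten invariants*, J. Algebraic Geom. 8 (1999).

[Bo] R. Borcherds, *The moduli space of Enriques surfaces and the fake monster Lie superalgebra*, Topology 35 (1996).

[CCIT] T. Coates, A. Corti, H. Iritani, H.-H. Tseng, *A mirror theorem for toric stacks*, Compos. Math. 151 (2015).

[CD] F. Cossec, I. Dolgachev, *Enriques Surfaces I*, Birkhäuser, 1989.

[CG] T. Coates, A. Givental, *Quantum Riemann–Roch, Lefschetz and Serre*, Ann. of Math. 165 (2007).

[CGL] H.-L. Chang, S. Guo, J. Li, *Polynomial structure of Gromov–Witten potential of quintic 3-folds*, Ann. of Math. 194 (2021); *BCOV's Feynman rule of quintic 3-folds*, arXiv:1810.00394.

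[CGT] T. Coates, A. Givental, H.-H. Tseng, *Virasoro constraints for toric bundles*, arXiv:1508.06282.

[FP] C. Faber, R. Pandharipande, *Relative maps and tautological classes*, J. Eur. Math. Soc. 7 (2005).

[GJR] S. Guo, F. Janda, Y. Ruan, *Structure of higher genus Gromov–Witten invariants of quintic 3-folds*, arXiv:1812.11908.

[GKMW] T. Grimm, A. Klemm, M. Mariño, M. Weiss, *Direct integration of the topological string*, JHEP 08 (2007).

[GWY] S. Guo, L. Wu, L. You, *Virasoro operators for relative Gromov–Witten theory*, arXiv:2611.30566.

[Ir] H. Iritani, *Quantum cohomology of blowups*, arXiv:2307.13555.

[KM] A. Klemm, M. Mariño, *Counting BPS states on the Enriques Calabi–Yau*, Comm. Math. Phys. 280 (2008).

[MP1] D. Maulik, R. Pandharipande, *A topological view of Gromov–Witten theory*, Topology 45 (2006).

[MP2] D. Maulik, R. Pandharipande, *New calculations in Gromov–Witten theory*, Pure Appl. Math. Q. 4 (2008).

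[Ob] G. Oberdieck, *Curve counting on the Enriques surface and the Klemm–Mariño formula*, arXiv:2305.11115.

[OP1] G. Oberdieck, A. Pixton, *Holomorphic anomaly equations and the Igusa cusp form conjecture*, Invent. Math. 213 (2018).

[OP2] G. Oberdieck, A. Pixton, *Gromov–Witten theory of elliptic fibrations: Jacobi forms and holomorphic anomaly equations*, Geom. Topol. 23 (2019).

[OW] G. Oberdieck, B. Williams, *Quasi-modular forms for the orthogonal group and Gromov–Witten theory of Enriques surfaces*, arXiv:2505.09535.

[Po] A. Pollack, *Automatic convergence for Siegel modular forms*, arXiv:2408.16392; *Automatic convergence for holomorphic modular forms*, arXiv:2603.00838.

[PPZ] R. Pandharipande, A. Pixton, D. Zvonkine, *Relations on $\overline M_{g,n}$ via 3-spin structures*, J. Amer. Math. Soc. 28 (2015).

[Ts] H.-H. Tseng, *Orbifold quantum Riemann–Roch, Lefschetz and Serre*, Geom. Topol. 14 (2010).

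[TT] X. Tang, H.-H. Tseng, *A quantum Leray–Hirsch theorem for banded gerbes*, arXiv:1602.03564.
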